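\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\pp}{{\mathbf p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Eo}{{\mathcal E}}
\newcommand{\No}{{\mathcal N}}
\newcommand{\Ko}{{\mathcal K}}
\newcommand{\Qo}{{\mathcal Q}}
\newcommand{\So}{{\mathcal S}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{The energy-momentum curve of a dilute Bose gas and the traveling waves of the Gross-Pitaevskii equation}
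\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the lowest energy of $N$ bosons with prescribed total momentum $P$ on the three-dimensional torus in the Gross-Pitaevskii limit. The result is uniform in $P$ and holds for all radial repulsive interactions of finite range, including hard spheres. Up to an error $\e|P|+C_\e$, this energy is given by the minimum of the Gross-Pitaevskii functional at fixed momentum. We deduce Landau's criterion for momenta up to order $N$, and we show that the lowest states of macroscopic momentum are mixtures of condensates in traveling waves. When the box is large compared to the healing length, the energy-momentum curve of the gas converges to that of the energy-minimizing solitary waves in $\R^3$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study $N$ bosons on the torus $\T=\R^3/\Z^3$, described by the Hamiltonian
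\begin{equation}\label{H}
H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}N^2V(N(x_i-x_j))
\end{equation}
on symmetric functions of $(x_1,\dots,x_N)\in\T^N$. Here $V\ge0$ is a potential of short range with scattering length $\fa$. The scaling in (\ref{H}) is the Gross-Pitaevskii limit. The gas is dilute, and the side of the box equals $\ell=\sqrt{8\pi\fa}$ healing lengths.

The total momentum $\PP=-i\sum_j\nabla_{x_j}$ is conserved and takes its values in $\La=2\pi\Z^3$. We are interested in
$$
E_N(P)=\inf\{\langle\Psi,H_N\Psi\rangle\;|\;\|\Psi\|=1,\ \PP\Psi=P\Psi\},\qquad P\in\La .
$$
The graph of $E_N$ is the lower edge of the energy-momentum spectrum, often called the {\it yrast line}.

Landau's explanation of superfluidity \cite{Lan} rests on a linear lower bound for $E_N(P)-E_N(0)$. In Bogoliubov's theory \cite{Bog}, this difference is the least energy of a family of quasi-particles with total momentum $P$ and dispersion law
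$$
\omega(k)=\sqrt{|k|^4+16\pi\fa|k|^2}.
$$
In dimension one, Lieb \cite{L} found a second branch of excitations below Bogoliubov's. At weak coupling it coincides with the energy-momentum curve of dark solitons \cite{IT}. In dimension three the same role is attributed to the traveling waves of the Gross-Pitaevskii equation, such as the vortex rings computed by Jones and Roberts \cite{JR}. We refer to \cite{KP,JSMK} for this identification, which is made there within the Gross-Pitaevskii approximation. The rigorous description of the edge of the spectrum is discussed at length as an open problem in \cite{CDZ}.

\medskip

Bogoliubov's predictions were proven by Seiringer \cite{S} in the mean-field limit (see also \cite{DN}). For (\ref{H}) with $V\in L^3$, they were proven by Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS}, who obtain the excitation spectrum below a threshold $\zeta$ with an error $O(N^{-1/4}(1+\zeta^3))$. These results and their later versions \cite{HST,RT} concern excitation energies not exceeding a small power of $N$. A traveling wave has energy and momentum of order $N$.

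At order $N$, the natural object is the functional
$$
\Eo(u)=\int_\T|\nabla u|^2+4\pi\fa(|u|^2-1)^2\,dx,
$$
together with the momentum $\pp(u)=\IM\int_\T\bar u\nabla u\,dx$. For $p\in\R^3$ we put
$$
e_{min}(p)=\inf\{\Eo(u)\;|\;u\in H^1(\T),\ \|u\|_2=1,\ \pp(u)=p\}
$$
and we denote by $\So_p$ the set of minimizers. They are traveling waves: for some $c\in\R^3$ and $\varpi\in\R$,
\begin{equation}\label{TW}
-\Delta u+ic\cdot\nabla u+8\pi\fa|u|^2u=\varpi u .
\end{equation}

The Gross-Pitaevskii theory of ground states in a rotating frame was derived in \cite{LS,NRS}. Results of that type, applied to $H_N-c\cdot\PP$, can only detect the convex envelope of $e_{min}$. On $[-2\pi,2\pi]^3$ this envelope equals $2\pi(|p_1|+|p_2|+|p_3|)$, so it carries no information on the interaction. The constraint on the momentum has therefore to be treated directly. The closest result we know of in this direction is \cite{LSY}, on the yrast line of a two-dimensional model restricted to the lowest Landau level. To our knowledge, the asymptotics of $E_N(P)$ for (\ref{H}) was not known beyond the range of Bogoliubov theory mentioned above.

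\medskip

Our only assumption is the following.

\medskip

{\bf (A)} The function $V:\R^3\to[0,\infty]$ is measurable and radial, it vanishes outside a ball $B(0,R_0)$, and the number $\fa$ defined by
\begin{equation}\label{scat}
4\pi\fa=\min\Big\{\int_{\R^3}|\nabla f|^2+\tfrac12Vf^2\,dx\;\Big|\;1-f\in\dot H^1(\R^3)\Big\}
\end{equation}
is positive.

\medskip

{\bf Main results.} We need the norm
\begin{equation}\label{norm}
\|p\|_*=\min\Big\{\sum_{k\in\La\setminus\{0\}}n_k\,\omega(k)\;\Big|\;n_k\in[0,\infty),\ \sum_kn_kk=p\Big\}.
\end{equation}
Its unit ball is the convex hull of the points $k/\omega(k)$. These points tend to $0$, so the ball is a polytope and the minimum is achieved with finitely many nonzero $n_k$.

\begin{Theorem}\label{T1}
Assume (A).

(i) For any $\e>0$ there are $C_\e$ and $N_\e$ such that for all $N\ge N_\e$ and all $P\in\La$,
$$
\Big|E_N(P)-4\pi\fa N-N\,e_{min}\Big(\frac PN\Big)\Big|\le\e\,{\rm dist}(P,N\La)+C_\e .
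$$

(ii) The function $e_{min}$ is continuous, and $e_{min}(p)=\|p\|_*+o(|p|)$ as $p\to0$.
\end{Theorem}

The points $NW$, $W\in\La$, are the momenta of the uniform flows, which have velocity $2W$. Theorem \ref{T1} shows that Bogoliubov's quasi-particles give the edge of the spectrum in the whole range $1\ll|P|\ll N$. It also yields both parts of Landau's criterion.

\begin{Corollary}\label{C1}
Assume (A).

(i) If $|P_N|\to\infty$ and $P_N/N\to0$, then $(E_N(P_N)-E_N(0))/\|P_N\|_*\to1$.

(ii) Let $W\in\La$ satisfy $|2W\cdot k|<\omega(k)$ for all $k\in\La\setminus\{0\}$. There are $c,\de,C>0$ such that, for large $N$,
$$
E_N(NW+P)-E_N(NW)\ge c|P|\qquad\mbox{whenever }C\le|P|\le\de N .
$$

(iii) Let $W,k\in\La$ satisfy $2W\cdot k>\omega(k)$. There are $c,\de,C>0$ such that, for large $N$ and all integers $n\in[C,\de N]$,
$$
E_N(NW-nk)-E_N(NW)\le-cn .
$$
\end{Corollary}

Next we describe the states. We denote by $\gamma^{(n)}_\Psi$ the $n$-particle reduced density matrix of $\Psi$, normalized to have trace one.

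\begin{Theorem}\label{T2}
Assume (A). Let $P_N/N\to p$, and let $\Psi_N$ be normalized, with momentum $P_N$ and energy $E_N(P_N)+o(N)$. There are a subsequence and a probability measure $\mu$ on $\So_p$ such that, for every $n\ge1$,
$$
\gamma^{(n)}_{\Psi_N}\longrightarrow\int_{\So_p}|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\mu(u)\qquad\mbox{in trace norm.}
$$
\end{Theorem}

Finally we let $\ell=\sqrt{8\pi\fa}$ tend to infinity. For functions on $\R^3$ that tend to $1$ at infinity, consider
$$
E(\psi)=\int_{\R^3}|\nabla\psi|^2+\tfrac12(|\psi|^2-1)^2\,dx,\qquad Q(\psi)=\IM\int_{\R^3}(\bar\psi-1)\nabla\psi\,dx,
$$
and let $E_{min}(s)$ be the infimum of $E$ under the constraint $Q_1=s$. This problem was solved in \cite{BGS,CM}. There is $q_0>0$ such that $E_{min}(s)=\sqrt2\,s$ on $[0,q_0]$. For $s>q_0$ one has $E_{min}(s)<\sqrt2\,s$, and the infimum is achieved by solitary waves. In the computations of \cite{JR} they form part of the lower branch, which consists of vortex rings when $s$ is large; see also \cite{BOS}.

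\begin{Theorem}\label{T3}
Let $q\in\R^3$.

(i) We have $\lim_{\fa\to\infty}\ell\,e_{min}(q/\ell^2)=E_{min}(|q|)$. Hence, if $P_N/N\to q/\ell^2$ for each $\fa$,
$$
\lim_{\fa\to\infty}\ \lim_{N\to\infty}\ \frac\ell N\big(E_N(P_N)-E_N(0)\big)=E_{min}(|q|).
$$

(ii) Let $|q|>q_0$, let $\fa_n\to\infty$, and let $u_n$ be a minimizer for $e_{min}(q/\ell_n^2)$. Along a subsequence, there are $y_n\in\T$ and $\alpha_n\in\R$ such that $e^{i\alpha_n}u_n(y_n+\cdot/\ell_n)\to\psi$ in $H^1_{loc}(\R^3)$. The limit has energy $E_{min}(|q|)$ and momentum $|q|$ in the direction of $q$, and for some $c\in(0,\sqrt2)$ it solves
\begin{equation}\label{TW3}
\Delta\psi+(1-|\psi|^2)\psi=ic\,\frac q{|q|}\cdot\nabla\psi\qquad\mbox{in }\R^3 .
\end{equation}
\end{Theorem}

In terms of the density $\rho$ and the healing length $\xi$, part (i) says that the lowest excitation energy at momentum $P$ is asymptotically $\rho\xi\,E_{min}(|P|/\rho\xi^2)$. The edge of the spectrum follows the phonon line up to $|P|=q_0\rho\xi^2$. Beyond this point it lies strictly below that line and is realized by solitary waves. This is the three-dimensional counterpart of Lieb's branch.

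The dilute limit is taken before the limit of a large box. We do not treat the thermodynamic limit at fixed density, to which the conjectures of \cite{CDZ} refer. For bounded $P$, Theorem \ref{T1} determines $E_N(P)$ only up to a constant, and \cite{BBCS} is more precise when $V\in L^3$.

\medskip

{\bf Notation.} The Hamiltonian is understood as a quadratic form. A {\it state} is a normalized symmetric function $\Psi\in H^1(\T^N)$ of finite energy, and $\av A=\langle\Psi,A\Psi\rangle$. The form splits over the eigenspaces of $\PP$, so the ground state energy is $E_N^0=\inf_PE_N(P)$.

For $r\in\La$, $a_r$ is the annihilation operator of the mode $e^{ir\cdot x}$. We put $n_r=a_r^*a_r$ and $\No_+=\sum_{r\ne0}n_r$. The projection of $L^2(\T)$ on the modes $|r|\le L$ is $\Pi_L$, and ${\mathbf e}_1,{\mathbf e}_2,{\mathbf e}_3$ is the canonical basis of $\R^3$.

The minimizer $f$ in (\ref{scat}) is radial and subharmonic, and $f(x)=1-\fa/|x|$ for $|x|\ge R_0$ (see \cite[Appendix C]{LSSY}). It follows that $\fa\le R_0$ and
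\begin{equation}\label{f}
\max(0,1-\fa/|x|)\le f\le1,\qquad 0\le\partial_{|x|}f\le\fa/|x|^2 .
\end{equation}

A sequence of triples $(N,P,\la)$ with $P\in\La$ is called {\it admissible} if
$$
N\to\infty,\qquad\la\to\infty,\qquad|P|\le\la\le7N .
$$

\medskip

{\bf Some ideas in the proofs.} We prove that the error in Theorem \ref{T1} is $o(\la)$ along every admissible sequence. Since $\la$ may grow arbitrarily slowly, the terms of order $N$ must be computed up to a bounded error.

In Section \ref{red} we bound $H_N$ from below by a Hamiltonian that involves finitely many modes. Completing a square in the interaction is an idea from \cite{BFS,FS}, and the modified annihilation operators that we use are close to those of \cite{Br,BBCO}. We keep only finitely many values of the total momentum of a pair, which makes the error terms quadratic. We also show that the discarded modes carry little momentum in probability, and not only on average. This is essential because $e_{min}$ is not convex. In Section \ref{low} we pass to classical fields by means of coherent states, as in \cite{LS}.

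For the upper bound (Section \ref{up}) we use Jastrow functions, which are known to give the ground state energy up to a bounded error \cite{BCOPS}. Their energy depends analytically on the condensate wave function, uniformly in $N$, and this provides the required precision. They are not eigenfunctions of $\PP$. We move all their components to the same momentum by multiplying them by powers of the phases of three Fourier coefficients of the density.

In Section \ref{large} we remove the long sound waves from a periodic function and transplant the rest to $\R^3$. The concavity of $E_{min}$ and the compactness of its minimizing sequences \cite{CM} then give Theorem \ref{T3}.

\section{Minimizing the Gross-Pitaevskii energy at fixed momentum}

For $u\in H^1(\T)$ with $\|u\|_2=1$, let
$$
b(u)=\min_{1\le j\le3}\Big|\int_\T|u|^2e^{2\pi ix_j}\,dx\Big| .
$$
If $b(u)>0$, the momentum of $u$ can be changed at a controlled cost. Indeed, let $\vartheta$ be periodic with $\partial_j\vartheta=s_j\cos(2\pi x_j-\theta_j)$. For a suitable choice of the $\theta_j$, the $j$-th component of $\pp(e^{i\vartheta}u)-\pp(u)$ is $s_j|\int|u|^2e^{2\pi ix_j}|$. Moreover, $\Eo(e^{i\vartheta}u)^{1/2}\le\Eo(u)^{1/2}+|s|$. Therefore
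\begin{equation}\label{shift0}
e_{min}(p)^{1/2}\le\Eo(u)^{1/2}+|p-\pp(u)|/b(u)\qquad\mbox{for all }p\in\R^3 .
\end{equation}

\begin{Lemma}\label{L21}
Let $p\in\R^3$.

(i) The set $\So_p$ is not empty and its elements solve (\ref{TW}).

(ii) For any $\e>0$ there is a trigonometric polynomial $u$ with $\|u\|_2=1$, $\pp(u)=p$, $b(u)>0$ and $\Eo(u)\le e_{min}(p)+\e$.

(iii) The function $e_{min}$ is continuous.
\end{Lemma}

{\it Proof.} The constraints mean that $m_r=|\hat u_r|^2$ is a probability on $\La$ with mean $p$. Fix a finite cube $K\subset\La$ whose convex hull contains $p$ in its interior. There is such a probability $m^0$ with support equal to $K$, so $e_{min}(p)<\infty$. The embeddings of $H^1(\T)$ in $H^{1/2}$ and in $L^4$ are compact. Hence minimizers exist and $e_{min}$ is lower semicontinuous.

Let $u\in\So_p$, and let $\mathcal A$ be the affine hull of the support of $\hat u$. Among functions with spectrum in $\mathcal A$, the constraints on the mass and on the components of the momentum parallel to $\mathcal A$ are independent at $u$, and they imply the other constraints. The spectrum of $|u|^2u$ also lies in $\mathcal A$. The Lagrange multiplier rule gives (\ref{TW}).

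For (ii), start from $u\in\So_p$ and replace $m$ by $(1-s)m+sm^0$ with $s>0$ small. Then set $m_r=0$ for very large $r$, and restore the mass and the mean by small changes at four affinely independent points of $K$. We obtain a finitely supported probability $m'$ with mean $p$, positive on $K$, such that $\sum(1+|r|^2)|m'_r-m_r|$ is as small as we wish. The function with Fourier coefficients of modulus $\sqrt{m'_r}$ and with the same phases as $\hat u_r$ is then close to $u$ in $H^1$. The three integrals that define $b$ are nonzero trigonometric polynomials of these phases. A small change of the phases thus makes $b>0$.

Finally, (ii) and (\ref{shift0}) show that $e_{min}$ is upper semicontinuous. \fin

For $\phi\in H^1(\T)$ with mean zero and for $t\in\R$, let
$$
\Qo(\phi)=\int_\T|\nabla\phi|^2+16\pi\fa(\RE\phi)^2\,dx,\qquad u_t=\frac{1+t\phi}{\|1+t\phi\|_2}.
$$

\begin{Lemma}\label{L22}
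(i) For any $\hat p\in\R^3$ and $\e>0$ there are a trigonometric polynomial $\phi$ with mean zero and $c>0$ such that $\Qo(\phi)\le\|\hat p\|_*+\e$ and, as $t\downarrow0$,
$$
\Eo(u_t)=t^2\Qo(\phi)+O(t^3),\qquad\pp(u_t)=t^2\hat p+O(t^4),\qquad b(u_t)\ge ct .
$$

(ii) We have $e_{min}(p)=\|p\|_*+o(|p|)$ as $p\to0$.
\end{Lemma}

{\it Proof.} Write $\phi=\alpha+i\beta$ with $\alpha,\beta$ real, and for $k\neq0$ put
$$
z_k=\frac{\omega(k)^{1/2}}{|k|}\,\hat\alpha_k+i\,\frac{|k|}{\omega(k)^{1/2}}\,\hat\beta_k .
$$
Separating the even and odd parts of $|z_k|^2$ in $k$, we find $\Qo(\phi)=\sum\omega(k)|z_k|^2$ and $\pp(\phi)=\sum k|z_k|^2$. In particular $\|\pp(\phi)\|_*\le\Qo(\phi)$. If $u=c_0+\phi$ with $c_0\ge0$ and $\|u\|_2=1$, then $|u|^2-1=2c_0\alpha+|\phi|^2-\|\phi\|_2^2$. Hence, for small $\phi$,
\begin{equation}\label{expand}
\Eo(u)=\Qo(\phi)+O(\|\phi\|_{H^1}^3),\qquad\pp(u)=\pp(\phi).
\end{equation}

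(i) Take optimal $n_k$ for $\hat p$ in (\ref{norm}), and increase the six numbers $n_{\pm2\pi{\mathbf e}_j}$ by the same small amount. Let $\phi$ correspond to $z_k=\sqrt{n_k}$. Since $\hat\alpha_k$ is a positive multiple of $z_k+\bar z_{-k}$, it does not vanish at $k=\pm2\pi{\mathbf e}_j$. This gives $b(u_t)\ge ct$, and the other statements follow from (\ref{expand}).

(ii) Let $p_n\to0$ and $p_n/|p_n|\to\hat p$. We use (i) with $t=|p_n|^{1/2}$ and (\ref{shift0}) to get $e_{min}(p_n)\le\|p_n\|_*+o(|p_n|)$. Conversely, up to a phase a minimizer has the form $c_0+\phi$, with $\|\phi\|_{H^1}^2\le Ce_{min}(p_n)\le C|p_n|$. Then (\ref{expand}) gives $e_{min}(p_n)\ge\|p_n\|_*-C|p_n|^{3/2}$. \fin

These two lemmas prove Theorem \ref{T1} (ii). They also imply that $e_{min}(p)\le C_1|p|$ for $|p|\le7$, and that for any $\e>0$ there is $\de>0$ such that
\begin{equation}\label{relcont}
|p|\le s\le7,\quad|p'-p|\le4\de s\qquad\Longrightarrow\qquad|e_{min}(p')-e_{min}(p)|\le\e s .
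\end{equation}
For small $s$ this follows from Lemma \ref{L22} (ii), and for the other values of $s$ from uniform continuity.

\section{Reduction to finitely many modes}\label{red}

Fix $L\ge M\ge1$ and let $J=\{r\in\La\;|\;|r|\le L\}$. In this section $k$ and $k'$ run over $\{k\in\La\;|\;|k|\le M\}$. We define
$$
B_k=\sum_{r,s\in J,\ r+s=k}a_ra_s,\qquad H_{M,L}=\sum_{r\in J}|r|^2n_r+\frac{4\pi\fa}N\sum_kB_k^*B_k,
$$
$$
\No_>=\sum_{r\notin J}n_r,\qquad\PP^J=\sum_{r\in J}r\,n_r .
$$
The constants $C_M$ and $C_{M,L}$ below depend only on $R_0$ and on their indices.

\begin{Proposition}\label{P31}
Let $N\ge\max(2|J|,8R_0)$. For any state $\Psi$ of momentum $P$,
$$
\av{H_N}\ge\av{H_{M,L}}+\frac L8\big\langle\No_>+|P-\PP^J|\big\rangle-\frac{C_M}{L^2}\av{\No_+}-C_{M,L}.
$$
\end{Proposition}

{\it Proof.} We may assume that $V$ is bounded. Indeed, replacing $V$ by $\min(V,n)$ lowers the energy, and the corresponding scattering lengths converge to $\fa$ by (\ref{scat}), weak lower semicontinuity and monotone convergence. The right-hand side depends on $V$ only through $\fa$ and $R_0$.

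Let $g=Vf\ge0$. Then $1-f=(8\pi|x|)^{-1}*g$, so that
\begin{equation}\label{I}
\int g=8\pi\fa,\qquad\int Vf^2=8\pi\fa-\frac I2,\qquad\mbox{where }I=\iint\frac{g(x)g(y)}{4\pi|x-y|}\,dx\,dy .
\end{equation}
In particular $I\le16\pi R_0$. The function $\hat g(\xi)=\int g(x)e^{-i\xi\cdot x}dx$ is real and even. It is bounded and Lipschitz, with constants depending only on $R_0$.

If $\Phi$ has at most $N$ particles and $\Xi$ is a unit vector with at most $N$ particles, then
$$
|\langle\Xi,B_k\Phi\rangle|\le\sum_{r\in J}\|a_r^*\Xi\|\,\|a_{k-r}\Phi\|\le\sqrt{(N+|J|)N}\,\|\Phi\| .
$$
Since $B_k$ commutes with the annihilation operators, we get
\begin{equation}\label{B}
\|B_k\Psi\|\le2N,\qquad\|a_sB_k\Psi\|\le2N\|a_s\Psi\| .
\end{equation}

{\it Step 1. A square in the interaction.} Write the positions of a pair as $X\pm z/2$. The interaction energy is
$$
\mathcal V=\frac12\int_\T\int_{\R^3}N^2V(Nz)\,\|\Theta(X,z)\|^2\,dz\,dX,\qquad\Theta=\sum_{r,s\in\La}e^{i(r+s)\cdot X+i(r-s)\cdot z/2}a_ra_s\Psi .
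$$
We use $\|\Theta\|^2\ge2\RE\langle\Theta,Z\rangle-\|Z\|^2$ with $Z=f(Nz)\sum_ke^{ik\cdot X}B_k\Psi$. This gives
\begin{equation}\label{V1}
\mathcal V\ge\frac1N\RE\sum_k\sum_{r+s=k}\hat g\Big(\frac{r-s}{2N}\Big)\langle a_ra_s\Psi,B_k\Psi\rangle-\frac1{2N}\int Vf^2\ \sum_k\|B_k\Psi\|^2 .
\end{equation}
In the terms with $r,s\in J$ we replace $\hat g$ by $\hat g(0)=8\pi\fa$. By (\ref{B}), the error is at most $C_{M,L}$. By symmetry in $r$ and $s$, the other terms of the first sum add up to $2\RE\sum_{r\notin J}\langle a_r\Psi,D_r\Psi\rangle$, where
$$
D_r=\frac1{2N}\sum_k\gamma_{r,k}\,a^*_{k-r}B_k,\qquad\gamma_{r,k}=\big(1+{\mathbf 1}_J(k-r)\big)\,\hat g\Big(\frac{r-k/2}N\Big).
$$

{\it Step 2. A square in the kinetic energy.} Put
$$
\xi_r=a_r\Psi+|r|^{-2}D_r\Psi,\qquad\Ko=\sum_{r\notin J}|r|^2\|\xi_r\|^2 .
$$
Adding the kinetic energy to (\ref{V1}) and using (\ref{I}), we obtain
\begin{equation}\label{V2}
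\av{H_N}\ge\av{H_{M,L}}+\Ko+\frac I{4N}\sum_k\|B_k\Psi\|^2-\sum_{r\notin J}\frac{\|D_r\Psi\|^2}{|r|^2}-C_{M,L}.
\end{equation}
Let $m_r=\sum_k\av{n_{k-r}}$. For $r\notin J$ we have $k-r\ne0$, so $\sum_{r\notin J}m_r\le C_M\av{\No_+}$. The commutation relations give
$$
\langle a^*_{k-r}B_k\Psi,a^*_{k'-r}B_{k'}\Psi\rangle=\de_{kk'}\|B_k\Psi\|^2+\langle a_{k'-r}B_k\Psi,a_{k-r}B_{k'}\Psi\rangle .
$$
By (\ref{B}), it follows that
\begin{equation}\label{D}
\Big|\,\|D_r\Psi\|^2-\frac1{4N^2}\sum_k\gamma_{r,k}^2\|B_k\Psi\|^2\Big|\le C_Mm_r,\qquad\|D_r\Psi\|^2\le C_M(1+m_r).
\end{equation}

The Green function $G(x)=\sum_{r\ne0}|r|^{-2}e^{ir\cdot x}$ equals $(4\pi|x|)^{-1}+O(1)$ for $|x|\le1/4$. Hence
$$
\sum_{r\ne0}\frac1{|r|^2}\,\hat g\Big(\frac{r-k/2}N\Big)^2=\iint g(x)g(y)\,e^{\frac{ik\cdot(x-y)}{2N}}\,G\Big(\frac{x-y}N\Big)dx\,dy=NI+O(M).
$$
The sum $\sum_{r\notin J}|r|^{-2}\gamma_{r,k}^2$ differs from this one only in the terms with $|r|\le L+M$. Thus
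\begin{equation}\label{gam}
\Big|\sum_{r\notin J}|r|^{-2}\gamma_{r,k}^2-NI\Big|\le C_{M,L}.
\end{equation}
By (\ref{B}), (\ref{D}) and (\ref{gam}), the terms containing $I$ in (\ref{V2}) cancel, and
\begin{equation}\label{V3}
\av{H_N}\ge\av{H_{M,L}}+\Ko-C_ML^{-2}\av{\No_+}-C_{M,L}.
\end{equation}

{\it Step 3. The modes outside $J$.} By (\ref{D}),
$$
\Sigma:=\sum_{r\notin J}|r|^{-4}\|D_r\Psi\|^2\le C_M+C_ML^{-4}\av{\No_+}.
$$
Since $a_r\Psi=\xi_r-|r|^{-2}D_r\Psi$, we have
\begin{equation}\label{Nhigh}
L^2\av{\No_>}\le2\Ko+2L^2\Sigma .
\end{equation}

Fix $j\in\{1,2,3\}$ and let $S={\rm sign}(P_j-\PP^J_j)$. This operator acts only on the modes in $J$. As $\Psi$ has momentum $P$,
$$
\big\langle|P_j-\PP^J_j|\big\rangle=\sum_{r\notin J}r_j\langle a_r\Psi,Sa_r\Psi\rangle\le\frac2L\Ko+L\Sigma+\Big|\sum_{r\notin J}\frac{r_j}{|r|^4}\langle D_r\Psi,SD_r\Psi\rangle\Big| .
$$
By (\ref{D}), the terms with $|r|\le L+M$ in the last sum contribute at most $C_{M,L}+C_ML^{-3}\av{\No_+}$. If $|r|>L+M$, then $S$ commutes with all $a_{k-r}$ and $a_{k-r}^*$, and the proof of (\ref{D}) shows that
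$$
\Big|\langle D_r\Psi,SD_r\Psi\rangle-\frac1{4N^2}\sum_k\gamma_{r,k}^2\langle B_k\Psi,SB_k\Psi\rangle\Big|\le C_Mm_r .
$$
For these $r$ we also have $|\gamma_{r,k}-\gamma_{-r,k}|\le CM/N$. Pairing $r$ with $-r$, then using the Cauchy-Schwarz inequality and (\ref{gam}), we find
$$
\Big|\sum_{|r|>L+M}\frac{r_j}{|r|^4}\gamma_{r,k}^2\Big|\le\frac{CM}N\sum_{r\notin J}\frac{|\gamma_{r,k}|}{|r|^3}\le\frac{CM}N\Big(\sum_{r\notin J}\frac{\gamma_{r,k}^2}{|r|^2}\Big)^{1/2}\le C_{M,L}.
$$
Therefore $L\av{|P_j-\PP_j^J|}\le2\Ko+C_ML^{-2}\av{\No_+}+C_{M,L}$. Summing over $j$ and adding (\ref{Nhigh}), we get
$$
L\big\langle\No_>+|P-\PP^J|\big\rangle\le8\Ko+C_ML^{-2}\av{\No_+}+C_{M,L}.
$$
Together with (\ref{V3}), this proves the Proposition. \fin

\section{The lower bound}\label{low}

We now replace the modes in $J$ by a classical field. The next lemma says that this field almost satisfies the constraints in the definition of $e_{min}$.

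\begin{Lemma}\label{L41}
Let $\e\in(0,\frac14)$ and $T\ge2$. For any sufficiently large $L$ there are $C$ and $N_0$ with the following property. Let $N\ge N_0$, let $\Psi$ be a state of momentum $P$, and put $X=\av{H_N}-4\pi\fa N+C$. Then $X\ge1$, and there is a probability measure $\mu$ on $\Pi_LL^2(\T)$ such that
\begin{equation}\label{h1}
(1-2\e)\,N\int\min(\Eo(u),T)\,d\mu(u)\le X,
\end{equation}
\begin{equation}\label{h2}
\int|N\pp(u)-P|\,d\mu\le\frac{16X}L+C\sqrt X,\qquad\int\big|\,\|u\|_2^2-1\big|\,d\mu\le\frac{16X}{LN}+\frac C{\sqrt N}.
\end{equation}
\end{Lemma}

{\it Proof.} {\it Step 1. A truncated functional.} Let
$$
\Eo_M(u)=\|\nabla u\|_2^2+4\pi\fa\big(\|\Pi_M(u^2)\|_2^2-2\|u\|_2^2+1\big)=\Eo(u)-4\pi\fa\|(1-\Pi_M)(u^2)\|_2^2 .
$$
By the embeddings $W^{1,3/2}\subset H^{1/2}$ and $H^1\subset L^6$,
$$
\|(1-\Pi_M)(u^2)\|_2^2\le CM^{-1}\|\nabla(u^2)\|_{3/2}^2\le CM^{-1}\|\nabla u\|_2^2\,\|u\|_{H^1}^2 .
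$$
We fix $M$ so large that $\Eo_M\ge\Eo-\e\|\nabla u\|_2^2$ whenever $\|u\|_2^2\le2$ and $\|\nabla u\|_2^2\le2T+32\pi\fa$. For all $u$ we have $\Eo_M\ge\|\nabla u\|_2^2-8\pi\fa\|u\|_2^2$. Combining these two bounds,
\begin{equation}\label{class}
\Eo_M(u)-\e\|\nabla u\|_2^2\ge(1-2\e)\min(\Eo(u),T)-(T+8\pi\fa\|u\|_2^2)\,{\mathbf 1}_{\{\|u\|_2^2>2\}} .
\end{equation}

{\it Step 2. Coherent states.} Factorize the Fock space over the modes in $J$ and outside $J$. For $z\in{\mathbf C}^J$, let $|z\rangle$ be the normalized coherent state of the first factor, so that $a_r|z\rangle=z_r|z\rangle$. Let $\mu$ be the probability measure $\|\langle z|\Psi\rangle\|^2\prod_r\pi^{-1}d^2z_r$. We identify $z$ with $u=N^{-1/2}\sum_{r\in J}z_re^{ir\cdot x}$. We use two standard facts.

First, $\int z^\alpha\bar z^\beta d\mu=\av{a^\alpha(a^*)^\beta}$ for all multi-indices $\alpha,\beta$. Second, averaging over the phases of the $z_r$ gives the law of $(|z_r|^2)_{r\in J}$: one draws the occupation numbers $(n_r)$ in the state $\Psi$, and then independent Gamma variables with mean and variance $n_r+1$.

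Given $(n_r)$, the variable $N\|u\|_2^2$ is thus a Gamma variable with mean and variance $N-\No_>+|J|\le3N/2$. By Chebyshev's inequality,
\begin{equation}\label{tail}
N\int_{\{\|u\|_2^2>2\}}(1+\|u\|_2^2)\,d\mu\le C .
\end{equation}
The first fact and the bound $0\le[B_k,B_k^*]\le4\sum_{r\in J}n_r+2|J|$ give
$$
\av{H_{M,L}}\ge N\int\|\nabla u\|_2^2+4\pi\fa\|\Pi_M(u^2)\|_2^2\,d\mu-C\ge4\pi\fa N+N\int\Eo_M\,d\mu-8\pi\fa\av{\No_>}-C .
$$
Also $\av{\No_+}\le N\int\|\nabla u\|_2^2\,d\mu+\av{\No_>}$. Let $L\geq M$ be so large that $C_ML^{-2}\le\e$ and $8\pi\fa+\e\le L/16$. Proposition \ref{P31}, (\ref{class}) and (\ref{tail}) then imply that, for a suitable $C$ in the definition of $X$,
\begin{equation}\label{master}
1+(1-2\e)N\int\min(\Eo,T)\,d\mu+\frac L{16}\big\langle\No_>+|P-\PP^J|\big\rangle\le X .
\end{equation}
This proves (\ref{h1}).

{\it Step 3. The constraints.} If $\|u\|_2^2\le2$, then $\sum_{r\ne0}|z_r|^2\le N\min(\Eo(u),T)$. Hence $\av{n_r}\le CX$ for $r\in J\setminus\{0\}$, by (\ref{tail}) and (\ref{master}). Given $n_r$, the mean square of $|z_r|^2-n_r$ is $n_r+2$. Since $N\pp(u)=\sum_rr|z_r|^2$, we get
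$$
\int|N\pp(u)-P|\,d\mu\le\big\langle|P-\PP^J|\big\rangle+\sum_{r\in J}|r|\sqrt{\av{n_r}+2}\le\frac{16X}L+C\sqrt X .
$$
In the same way, $\int|N\|u\|_2^2-N|\,d\mu\le\av{\No_>}+|J|+\sqrt{2N}$. This gives (\ref{h2}). \fin

The inequality $X\ge1$ shows that
\begin{equation}\label{gs}
E_N^0\ge4\pi\fa N-C
\end{equation}
for large $N$. For $V\in L^3$ this was proven in \cite{BBCS2}.

\begin{Proposition}\label{P42}
Along any admissible sequence, $E_N(P)\ge4\pi\fa N+Ne_{min}(P/N)-o(\la)$.
\end{Proposition}

{\it Proof.} Let $p=P/N$ and $s=\la/N$. It suffices to consider states of momentum $P$ with $\av{H_N}-4\pi\fa N\le Ne_{min}(p)\le C_1\la$. Fix $\e\in(0,\frac14)$, let $\de\le\e$ be as in (\ref{relcont}), and take $T=\max(2,7C_1)$.

For fixed $L$ we eventually have $X\le2C_1\la$. By (\ref{h2}) and Markov's inequality, we may choose $L$ so large that the set
$$
\Gamma=\big\{u\;\big|\;|\pp(u)-p|\le\de s,\ \big|\,\|u\|_2^2-1\big|\le\de\big\}
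$$
eventually satisfies $\mu(\Gamma)\ge1-\e$.

Let $u\in\Gamma$ and $m=\|u\|_2^2$. Since $\int(|u|^2-1)^2\ge\int(|u|^2-m)^2$, we have $\Eo(u)\ge\min(m,m^2)\,\Eo(u/\sqrt m)$. The momentum of $u/\sqrt m$ is within $4\de s$ of $p$. By (\ref{relcont}),
$$
\min(\Eo(u),T)\ge(1-\de)^2\big(e_{min}(p)-\e s\big).
$$
Now (\ref{h1}) gives $\av{H_N}-4\pi\fa N\ge Ne_{min}(p)-C'\e\la-o(\la)$, where $C'$ does not depend on $\e$. \fin

\section{The upper bound}\label{up}

We begin with a many-body version of (\ref{shift0}). For $j=1,2,3$, let
$$
\rho_j(x_1,\dots,x_N)=\sum_{n=1}^Ne^{2\pi i\,{\mathbf e}_j\cdot x_n}.
$$

\begin{Lemma}\label{L51}
Let $\Psi$ be a state, $P\in\La$ and $b>0$. Let $\varrho$ be the probability, in the state $\Psi$, that $\min_j|\rho_j|\ge2b$. If $\varrho>0$, then
$$
\Big(\varrho\,\big(E_N(P)-E_N^0\big)\Big)^{1/2}\le\Big(\av{H_N}-E_N^0+\frac{CN}{b^2}\Big)^{1/2}+\frac{\sqrt{3N}}b\,\|(\PP-P)\Psi\|,
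$$
where $C$ is a universal constant.
\end{Lemma}

{\it Proof.} Let $\fq\ge0$ be the quadratic form of $H_N-E_N^0$. Put $\chi=\sin\theta$, where
$$
\theta=\frac\pi2\min\Big(1,\big(b^{-1}\min_j|\rho_j|-1\big)_+\Big).
$$
Since $|\nabla\rho_j|=2\pi\sqrt N$, we have
$$
\fq(\chi\Psi)\le\fq(\Psi\sin\theta)+\fq(\Psi\cos\theta)=\fq(\Psi)+\int|\nabla\theta|^2|\Psi|^2\le\fq(\Psi)+CN/b^2 .
$$
The function $\chi$ is invariant under simultaneous translation of all particles. Hence the components of $\chi\Psi$ of momentum $P'$ are $\Phi_{P'}=\chi\Psi_{P'}$, where the $\Psi_{P'}$ are those of $\Psi$.

Write $P-P'=2\pi(m_1,m_2,m_3)$ and $e^{i\vartheta}=\prod_j(\rho_j/|\rho_j|)^{m_j}$. Then $e^{i\vartheta}\Phi_{P'}$ is symmetric, has finite energy and has momentum $P$. On the support of $\chi$ we have $|\nabla\vartheta|\le\sqrt{3N}\,|P-P'|/b$. For $\Phi=\Phi_{P'}$,
$$
\fq(e^{i\vartheta}\Phi)=\fq(|\Phi|)+\Big\|\frac{\IM(\bar\Phi\nabla\Phi)}{|\Phi|}+|\Phi|\nabla\vartheta\Big\|^2,
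$$
and the same identity holds with $\vartheta=0$. As $\fq(|\Phi|)\ge0$, the triangle inequality gives
$$
\big(E_N(P)-E_N^0\big)^{1/2}\|\Phi_{P'}\|\le\fq(e^{i\vartheta}\Phi_{P'})^{1/2}\le\fq(\Phi_{P'})^{1/2}+\frac{\sqrt{3N}}b|P-P'|\,\|\Psi_{P'}\| .
$$
We take the $\ell^2$ norm in $P'$ and use $\|\chi\Psi\|^2\ge\varrho$. \fin

Next we construct the trial states. For $2R_0/N\le R\le1/4$, let $F$ be the periodic function equal to $\min(1,f(Nx)/f(NR))$ on $[-\frac12,\frac12]^3$. Put
$$
w=1-F^2,\qquad\sigma=|\nabla F|^2+\tfrac12N^2V(N\cdot)F^2,\qquad\tau=R^{1/2}+(NR)^{-1}.
$$
The functions $w$ and $\sigma$ vanish for $|x|>R$. From (\ref{scat}) and (\ref{f}) we get
\begin{equation}\label{F}
0\le w\le\frac C{N|x|},\qquad|\nabla F|\le\frac C{N|x|^2},\qquad\int_\T\sigma=\frac{4\pi\fa}N\Big(1-\frac\fa{NR}\Big)^{-1}.
\end{equation}
In particular $\|w\|_2\le CR^{1/2}/N$ and $\|\nabla F\|_1\le CR/N$.

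For a complex function $\nu\in L^2(\T)$ and a finite family $Y$ of points of $\T$, let
$$
Z_n[\nu]=\int_{\T^n}\prod_{i<j}F^2(x_i-x_j)\prod_i\nu(x_i)\,dx,\qquad Z_0=1,\qquad F_Y=\prod_{y\in Y}F^2(\cdot-y).
$$
The next lemma is proven by an induction of Kirkwood-Salsburg type (see \cite{BPK} for this method in the canonical ensemble).

\begin{Lemma}\label{L52}
(i) Let $A\ge1$. If $R$ is small enough, depending on $A$, and if $\int\nu=1$ and $\|\nu\|_2\le A$, then for $1\le n\le N$ we have $Z_n[\nu]\ne0$ and
$$
\Big|\frac{Z_n[\nu]}{Z_{n-1}[\nu]}-1\Big|\le C_AR^{1/2},\qquad\Big|\frac{Z_n[\nu F_Y]}{Z_n[\nu]}-1\Big|\le C_A2^{|Y|}R^{1/2}.
$$

(ii) If $R$ is small and $n\le N$, the function $\Omega_n(h)=\log(Z_n[1+h]/Z_n[1])$ is holomorphic on the ball $\|h\|_2<\frac12$, and $|\Omega_n(h)-n\int h|\le Cn\|h\|_2^2$.
\end{Lemma}

{\it Proof.} (i) Let $\beta=NA\|w\|_2$ and $\theta=e^{4\beta}-1$. For small $R$ we have $\theta\le C_AR^{1/2}$ and $A\theta\le\frac12$. Writing $Z_n=Z_n[\nu]$, we prove by induction that
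\begin{equation}\label{ind}
|Z_n-Z_{n-1}|\le A\theta|Z_{n-1}|,\qquad|Z_n[\nu F_Y]-Z_n|\le(2^{|Y|}-1)\,\theta\,|Z_n|\quad\mbox{for all }Y .
\end{equation}
The second inequality is trivial for $n=0$. Since $Z_n=\int\nu(y)Z_{n-1}[\nu F_{\{y\}}]\,dy$, the first inequality at rank $n$ follows from the second one at rank $n-1$. The induction hypothesis then gives
$$
|Z_{n-m}[\nu F_{Y'}]|\le2^{|Y'|}|Z_{n-m}|\le2^{|Y'|+m}|Z_n|\qquad\mbox{for }1\le m\le n\mbox{ and all }Y'.
$$
Expanding $\prod_i(1-w(x_i-y))$, we find that $Z_n[\nu F_YF_{\{y\}}]-Z_n[\nu F_Y]$ equals
$$
\sum_{m=1}^n\binom nm\int_{\T^m}\prod_{i\le m}\big(-w(x_i-y)\,\nu(x_i)F_Y(x_i)\big)\prod_{i<j\le m}F^2(x_i-x_j)\;Z_{n-m}[\nu F_YF_{\{x_1,\dots,x_m\}}]\,dx .
$$
Its modulus is at most $\sum_{m\ge1}\frac{\beta^m}{m!}2^{|Y|+2m}|Z_n|=2^{|Y|}\theta|Z_n|$. Adding the points of $Y$ one at a time, we obtain the second inequality in (\ref{ind}).

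(ii) We apply (i) to $\nu=(1+h)/\int(1+h)$, with $A=3$. It shows that $\Omega_n$ is holomorphic and bounded by $Cn$. We have $\Omega_n(0)=0$, and $\Omega_n'(0)h=n\int h$ by translation invariance. The Schwarz lemma gives the estimate. \fin

For $u$ smooth with $\|u\|_2=1$, let $\Psi_u$ be the normalized multiple of $\prod_iu(x_i)\prod_{i<j}F(x_i-x_j)$. We write $d_j(u)=\int|u|^2e^{2\pi ix_j}$.

\begin{Lemma}\label{L53}
(i) Let $u$ be a fixed normalized trigonometric polynomial. If $N\to\infty$ and $\tau\to0$, then in the state $\Psi_u$ we have $\av{H_N}=N(4\pi\fa+\Eo(u)+o(1))$ and
$$
\|(\PP-N\pp(u))\Psi_u\|+\|(\rho_j-Nd_j(u))\Psi_u\|=o(N).
$$

(ii) Let $\phi$ be a fixed trigonometric polynomial with mean zero, and let $u=u_t$. If $t>0$ and $R$ are small, then in the state $\Psi_u$,
$$
|\av{H_N}-4\pi\fa N-N\Eo(u)|\le C(R^{-1}+\tau Nt^2),
$$
$$
\|(\PP-N\pp(u))\Psi_u\|\le C(\tau Nt^2+\sqrt N\,t),\qquad\|(\rho_j-Nd_j(u))\Psi_u\|\le C(\tau Nt+\sqrt N).
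$$
\end{Lemma}

{\it Proof.} {\it Step 1. Proof of (i).} Let $\nu=u\bar u$. The density of the first $m$ particles at $Y=(y_1,\dots,y_m)$ is
$$
\prod_i\nu(y_i)\prod_{i<j}F^2(y_i-y_j)\,\kappa_m(Y),\qquad\kappa_m(Y)=\frac{Z_{N-m}[\nu F_Y]}{Z_N[\nu]} .
$$
By Lemma \ref{L52} (i), $\kappa_m=1+O(R^{1/2})$ for $m\le3$. For real $G$ we have
$$
\int|\nabla(uG)|^2=\int|u|^2|\nabla G|^2-G^2\RE(\bar u\Delta u).
$$
Using this in each variable, we find
\begin{multline}\label{en}
\frac{\av{H_N}}N=-\frac12\int(\bar u\Delta u+u\Delta\bar u)\,\kappa_1+(N-1)\iint\sigma(x-y)\,\nu(x)\nu(y)\,\kappa_2\\
+(N-1)(N-2)\iiint(F\nabla F)(x-y)\cdot(F\nabla F)(x-z)\,F^2(y-z)\,\nu(x)\nu(y)\nu(z)\,\kappa_3 .
\end{multline}
By (\ref{F}), the second term is $4\pi\fa\int\nu^2+O(\tau)$ and the third one is $O(R^2)$.

The operator $\PP$ annihilates $\prod F(x_i-x_j)$. Hence $\av\PP=-iN\int\bar u\nabla u\,\kappa_1$. Also $\av{\rho_j}=N\int\nu\,e^{2\pi ix_j}\kappa_1$. Therefore the three quantities
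$$
D_0=\frac{\av{H_N}}N-4\pi\fa-\Eo(u),\qquad D_1=\frac{\av\PP}N-\pp(u),\qquad D_2=\frac{\av{\rho_j}}N-d_j(u)
$$
are $O(\tau)$. With $\pi_j=-i\bar u\,\partial_ju$, we also have
$$
\|\PP_j\Psi_u\|^2=N\int|\partial_ju|^2\kappa_1+N(N-1)\iint\overline{\pi_j(x)}\,\pi_j(y)F^2(x-y)\,\kappa_2=N^2\big(\pp_j(u)^2+o(1)\big).
$$
Similarly $\|\rho_j\Psi_u\|^2=N^2(|d_j(u)|^2+o(1))$. This proves (i).

{\it Step 2. The case $u=1$.} Here $D_1=D_2=0$. For $|Y|=m\le3$, the function $h=F_Y-1$ satisfies $\|h\|_2\le C/N$ and $\int h=-m\|w\|_1+O(N^{-2})$. By Lemma \ref{L52} (ii), $\kappa_m$ is a constant times $1+O(1/N)$. The $m$-particle density has integral one, so $\kappa_m=1+O(1/N)$.

The second term in (\ref{en}) is then $4\pi\fa+O((NR)^{-1})$. Since $\int F\nabla F=0$, the third term is bounded by
$$
CN\|\nabla F\|_1^2+N^2\iint|\nabla F(y)|\,|\nabla F(z)|\,w(y-z)\,dy\,dz\le C/N .
$$
Thus $|D_0|\le C/(NR)$ for $u=1$.

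{\it Step 3. Analyticity.} In the formulas of Step 1, and in $\Eo$, $\pp$ and $d_j$, replace the pair $(u,\bar u)$ by
$$
(1+\zeta^2\|\phi\|_2^2)^{-1/2}\,(1+\zeta\phi,\ 1+\zeta\bar\phi),
$$
where $\zeta$ belongs to a small complex disc that depends only on $\phi$. We still have $\int\nu=1$. The estimates on $D_0,D_1,D_2$ used only Lemma \ref{L52} (i) and bounds on the $C^2$ norms of the pair. Hence the $D_i$ are holomorphic in $\zeta$ and bounded by $C\tau$.

The derivatives $D_0'(0)$ and $D_1'(0)$ are real-linear functions of $\phi$, and they are invariant under translations of $\phi$. They vanish because the average of the translates of $\phi$ is zero. The Schwarz lemma and Step 2 give, for $\zeta=t$,
$$
|D_0|\le\frac C{NR}+C\tau t^2,\qquad|D_1|\le C\tau t^2,\qquad|D_2|\le C\tau t .
$$

{\it Step 4. Fluctuations.} Let $\chi$ be a real function on $\T$ with $|\chi|\le1$. The variance of $\sum_i\chi(x_i)$ in the state $\Psi_u$ is the second derivative of $\zeta\mapsto\Omega_N(\nu e^{\zeta\chi}-1)$ at $0$. For small $t$, it is at most $CN$ by Lemma \ref{L52} (ii) and Cauchy's estimate. We apply this to the real and imaginary parts of $e^{2\pi ix_j}$ and of $t^{-1}\nabla u/u$, which are bounded. Since $\PP\Psi_u=-i\sum_i(\nabla u/u)(x_i)\Psi_u$, part (ii) follows. \fin

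\begin{Proposition}\label{P54}
Along any admissible sequence, $E_N(P)\le4\pi\fa N+Ne_{min}(P/N)+o(\la)$.
\end{Proposition}

{\it Proof.} Passing to a subsequence, we may assume that $\la/N\to s\in[0,7]$ and $P/\la\to\hat p$. Fix $\e>0$.

If $s>0$, let $u$ be given by Lemma \ref{L21} (ii) for the momentum $s\hat p$, with $\e s$ in place of $\e$. If $s=0$, let $u=u_t$ be given by Lemma \ref{L22} (i), with $t=(\la/N)^{1/2}$. In both cases, Theorem \ref{T1} (ii) shows that
$$
N\Eo(u)\le Ne_{min}(P/N)+\e\la+o(\la),\qquad N\pp(u)=P+o(\la),\qquad Nb(u)\ge c\sqrt{N\la},
$$
for some $c>0$ independent of $N$.

Take $R=\la^{-1/2}$. Then $\tau\to0$ and $R^{-1}=o(\la)$. By Lemma \ref{L53}, the state $\Psi_u$ satisfies $\av{H_N}=4\pi\fa N+N\Eo(u)+o(\la)$ and
$$
\|(\PP-P)\Psi_u\|=o(\la),\qquad\|(\rho_j-Nd_j(u))\Psi_u\|=o(\sqrt{N\la}).
$$
We apply Lemma \ref{L51} with $b=\frac c4\sqrt{N\la}$. Chebyshev's inequality gives $\varrho\to1$, and (\ref{gs}) gives $\av{H_N}-E_N^0=O(\la)$. Hence
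$$
\big(E_N(P)-E_N^0\big)^{1/2}\le\big(\av{H_N}-E_N^0\big)^{1/2}+o(\sqrt\la),
$$
that is, $E_N(P)\le\av{H_N}+o(\la)$. Since $\e$ is arbitrary, the Proposition follows. \fin

\section{The edge of the spectrum and the lowest states}

{\it Proof of Theorem \ref{T1} (i).} For $W\in\La$, multiplication by $\prod_je^{iW\cdot x_j}$ and by $e^{iW\cdot x}$ shows that
\begin{equation}\label{gal}
\begin{array}{c}
E_N(P+NW)=E_N(P)+2W\cdot P+N|W|^2,\\[4pt]
e_{min}(p+W)=e_{min}(p)+2W\cdot p+|W|^2 .
\end{array}
\end{equation}
Thus $E_N(P)-Ne_{min}(P/N)$ is $N\La$-periodic. It suffices to consider those $P$ for which $|P|={\rm dist}(P,N\La)\le\sqrt3\,\pi N$.

Suppose that the statement fails for some $\e\in(0,1)$. For each $n$ there are then $N_n\ge n$ and $P_n$ as above for which the error exceeds $\e|P_n|+n$. The sequence $(N_n,P_n,|P_n|+n)$ is admissible, and this contradicts Propositions \ref{P42} and \ref{P54}. \fin

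{\it Proof of Corollary \ref{C1}.} By Theorem \ref{T1}, for any $\e>0$ there are $C$ and $\de$ such that, for large $N$,
$$
\big|E_N(P)-E_N(0)-\|P\|_*\big|\le\e|P|\qquad\mbox{if }C\le|P|\le\de N .
$$
This gives (i). By (\ref{gal}),
$$
E_N(NW+P)-E_N(NW)=E_N(P)-E_N(0)+2W\cdot P .
$$
In case (ii) we have $\theta:=\max_k|2W\cdot k|/\omega(k)<1$, and (\ref{norm}) gives $|2W\cdot P|\le\theta\|P\|_*$. In case (iii) we use $\|nk\|_*\le n\omega(k)$. It remains to take $\e$ small. \fin

{\it Proof of Theorem \ref{T2}.} By Theorem \ref{T1}, $\av{H_N}/N\to4\pi\fa+e_{min}(p)$. In particular ${\rm Tr}(-\Delta\gamma^{(1)}_{\Psi_N})$ is bounded, so the matrices $\gamma^{(1)}_{\Psi_N}$ are relatively compact in trace norm. In this situation the quantum de Finetti theorem \cite[Section 2]{LNR} provides a subsequence, and a probability measure $\mu$ on the unit sphere of $L^2(\T)$, such that
$$
\gamma^{(n)}_{\Psi_N}\to\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\mu
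$$
in trace norm for all $n$. We have to show that $\mu$ is carried by $\So_p$.

Divide the inequality of Proposition \ref{P31} by $N$ and let $N\to\infty$. We get
$$
\int\|\nabla\Pi_Lu\|_2^2+4\pi\fa\big\|\Pi_M\big((\Pi_Lu)^2\big)\big\|_2^2\,d\mu\le4\pi\fa+e_{min}(p)+C_ML^{-2}.
$$
Letting $L\to\infty$ and then $M\to\infty$, Fatou's lemma gives $\int\Eo\,d\mu\le e_{min}(p)$.

The observable $\PP^J/N$ is bounded by $L$, and its moments converge to those of $\pp(\Pi_Lu)$ under $\mu$. Moreover, $\av{|P_N-\PP^J|}\le L^{-1}\av{H_N}$. Hence $\int|\pp(\Pi_Lu)-p|\,d\mu\le C/L$, and so $\pp(u)=p$ for $\mu$-almost every $u$. It follows that $\Eo(u)=e_{min}(p)$ for $\mu$-almost every $u$. \fin

\section{Large boxes}\label{large}

We first recall what we need about $E_{min}$. The momentum of an arbitrary function of finite energy is defined in \cite{CM}, with the opposite sign convention.

\begin{Theorem}[{\cite[Theorem 1.1, Corollary 3.4 and Section 4]{CM}}]\label{TCM}
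\ 

(i) The function $E_{min}$ is concave and increasing on $[0,\infty)$, $E_{min}(s)\le\sqrt2\,s$, and $E_{min}(s)/s\to0$ as $s\to\infty$. The number $q_0=\inf\{s>0\;|\;E_{min}(s)<\sqrt2\,s\}$ is positive and finite.

(ii) Let $s>q_0$, $Q_1(\psi_n)\to s$ and $E(\psi_n)\to E_{min}(s)$. After translations, a subsequence converges almost everywhere to a minimizer $\psi$, and the gradients converge in $L^2$. Any minimizer solves (\ref{TW3}) in the direction ${\mathbf e}_1$, for some $c\in(0,\sqrt2)$.

(iii) Any function of finite energy can be approximated, in energy and momentum, by functions that are constant outside a ball.
\end{Theorem}

By rotation invariance, $E(\psi)\ge E_{min}(|Q(\psi)|)$ whenever $\psi-1\in H^1(\R^3)$.

Let $\T_\ell=\R^3/\ell\Z^3$. For functions on $\T_\ell$, let $E^\ell$ be given by the same formula as $E$, and let $Q^\ell(\psi)=\IM\int\bar\psi\nabla\psi$. If $u(x)=\psi(\ell x)$ and $\ell^2=8\pi\fa$, then $\Eo(u)=\ell^{-1}E^\ell(\psi)$ and $\pp(u)=\ell^{-2}Q^\ell(\psi)$. Hence
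\begin{equation}\label{resc}
\ell\,e_{min}(q/\ell^2)=\min\Big\{E^\ell(\psi)\;\Big|\;Q^\ell(\psi)=q,\ \int_{\T_\ell}(|\psi|^2-1)\,dx=0\Big\}.
\end{equation}

A periodic function of bounded energy cannot simply be cut off, because it may contain sound waves of wavelength $\ell$. The next lemma removes them first.

\begin{Lemma}\label{L72}
Let $\ell\to\infty$. For each $\ell$, let $\psi\in H^1(\T_\ell)$ satisfy $\int(|\psi|^2-1)=0$ and $\int\psi\ge0$, and assume that $E^\ell(\psi)$ is bounded. Then there are a cube $\mathcal C$ of side $\ell$, a function $\chi\in1+H^1_0(\mathcal C)$ and a function $h$ with $\|h\|_{C^1}\to0$ such that
\begin{equation}\label{transp}
E^\ell(\psi)\ge E(\chi)+\sqrt2\,|Q^\ell(\psi)-Q(\chi)|-o(1),
\end{equation}
and $\psi=e^h\chi$ at all points of $\mathcal C$ whose distance to $\partial\mathcal C$ exceeds $1$.
\end{Lemma}

{\it Proof.} All norms are taken on $\T_\ell$. Put $\eta=|\psi|^2-1$ and $\beta=\IM\psi$; both have mean zero. Let $c\ge0$ be the mean of $\psi$. By Poincar\'e's inequality, $1-c^2=\ell^{-3}\|\psi-c\|_2^2\le C/\ell$. The Sobolev inequality then gives $\|\psi-1\|_6\le C$.

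Let $\de=\ell^{-1/4}$. Let $\theta$ and $\varsigma$ be the orthogonal projections of $\beta$ and $\eta$ on the frequencies of modulus at most $\de$, and put $h=\frac12\varsigma+i\theta$. By the Sobolev and Bernstein inequalities,
\begin{equation}\label{bern}
\|\theta\|_6\le C,\qquad\|h\|_{C^1}+\|\nabla h\|_3+\|\varsigma\|_3+\|\nabla\varsigma\|_2\le C\de^{1/2}.
\end{equation}
We define $\tilde\psi=e^{-h}\psi$.

{\it Step 1. Energy and momentum of $\tilde\psi$.} Let $Y=e^h\nabla\tilde\psi=\nabla\psi-\psi\nabla h$. By (\ref{bern}) and H\"older's inequality, the following identities hold up to errors that are $O(\de^{1/2})$ in $L^2$:
$$
Y=\nabla\psi-i\nabla\theta,\qquad|\tilde\psi|^2-1=\eta-\varsigma,\qquad(e^{-\varsigma}-1)\bar\psi=-\varsigma .
$$
The first two identities and orthogonality give
$$
E^\ell(\tilde\psi)=E^\ell(\psi)-\|\nabla\theta\|_2^2-\tfrac12\|\varsigma\|_2^2+O(\de^{1/2}).
$$
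Since $Q^\ell(\tilde\psi)=\int e^{-\varsigma}\IM(\bar\psi Y)$, the first and third identities give
$$
Q^\ell(\tilde\psi)=Q^\ell(\psi)-\int\eta\nabla\theta-\int\varsigma\nabla(\beta-\theta)+O(\de^{1/2})=Q^\ell(\psi)-\int\varsigma\nabla\theta+O(\de^{1/2}).
$$
We have $\sqrt2\,|\int\varsigma\nabla\theta|\le\|\nabla\theta\|_2^2+\frac12\|\varsigma\|_2^2$. Therefore
\begin{equation}\label{tr1}
E^\ell(\psi)\ge E^\ell(\tilde\psi)+\sqrt2\,|Q^\ell(\psi)-Q^\ell(\tilde\psi)|-C\de^{1/2}.
\end{equation}

{\it Step 2. An $L^2$ bound.} Let $\varphi=e^{-i\theta}\psi$, so that $\|\varphi-1\|_6\le C$. Using $\RE\psi=1+\frac12(\eta-|\psi-1|^2)$, we find
$$
|\IM\varphi|\le|\beta-\theta|+|\beta|\theta^2+|\theta|^3+|\theta|\big(|\eta|+|\psi-1|^2\big).
$$
As $\|\beta-\theta\|_2\le\de^{-1}\|\nabla\beta\|_2$, it follows that $\|\IM\varphi\|_2\le C/\de$. Considering separately the cases $\RE\varphi\ge0$ and $\RE\varphi<0$, we see that
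$$
|\varphi-1|\le\sqrt2\,|\IM\varphi|+|\eta|+|\varphi-1|^3 .
$$
Hence $\|\varphi-1\|_2\le C/\de$. The function $v=\tilde\psi-1=e^{-\varsigma/2}\varphi-1$ thus satisfies $\|v\|_2\le C/\de$ and $\|v\|_6\le C$. Consequently
$$
\int_{\T_\ell}|\nabla v|^2+|v|^2+|v|^4\,dx\le C\de^{-2}.
$$

{\it Step 3. The cut-off.} Averaging over translations, we find a cube $\mathcal C$ of side $\ell$ whose inner boundary layer of width $1$ contributes at most $C\de^{-2}/\ell=C\ell^{-1/2}$ to the last integral. Let $\zeta$ be the minimum of $1$ and of the distance to $\R^3\setminus\mathcal C$, and put $\chi=1+\zeta v$. We have $Q^\ell(\tilde\psi)=\IM\int_{\mathcal C}\bar v\nabla v$ and $Q(\chi)=\IM\int_{\mathcal C}\zeta^2\bar v\nabla v$. Thus $E(\chi)-E^\ell(\tilde\psi)\to0$ and $Q(\chi)-Q^\ell(\tilde\psi)\to0$, and (\ref{transp}) follows from (\ref{tr1}). \fin

{\it Proof of Theorem \ref{T3}.} (i) We may assume $q\ne0$. Fix $\e>0$. By Theorem \ref{TCM} (iii), a dilation and a rotation, there is $\psi$ such that $\psi-1\in H^1(\R^3)$ has compact support, $Q(\psi)=q$ and $E(\psi)\le E_{min}(|q|)+\e$.

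For large $\ell$ and $s$ near $1$, we regard $\psi(\cdot/s)$ as a function on $\T_\ell$. The mean of its squared modulus is $m=1+s^3\ell^{-3}\int(|\psi|^2-1)$. We choose $s=s(\ell)\to1$ such that $s^2=m$. Then $m^{-1/2}\psi(\cdot/s)$ satisfies the constraints in (\ref{resc}). Its energy is at most $\max(m^{-1},m^{-2})E(\psi(\cdot/s))$. Hence
$$
\limsup_{\ell\to\infty}\ \ell\,e_{min}(q/\ell^2)\le E_{min}(|q|).
$$

Now apply Lemma \ref{L72} to minimizers in (\ref{resc}), multiplied by suitable phases. We obtain
\begin{equation}\label{last}
\ell\,e_{min}(q/\ell^2)\ge E(\chi)+\sqrt2\,|q-Q(\chi)|-o(1),\qquad E(\chi)\ge E_{min}(|Q(\chi)|).
\end{equation}
By Theorem \ref{TCM} (i), $E_{min}$ is Lipschitz with constant $\sqrt2$. The right-hand side of the first inequality is therefore at least $E_{min}(|q|)-o(1)$. This proves the first limit in (i), and the second one follows from Theorem \ref{T1}.

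(ii) Let $\psi_n$ be the rescaled minimizers, with $\int\psi_n\ge0$, and let $\chi_n$, $h_n$, $\mathcal C_n$ be given by Lemma \ref{L72}. Put $c_*=E_{min}(|q|)/|q|<\sqrt2$. Since $E_{min}$ is concave and increasing,
$$
E_{min}(|q|)-E_{min}(s)\le c_*(|q|-s)_+\qquad\mbox{for all }s\ge0 .
$$
By (i) and (\ref{last}), we get $(\sqrt2-c_*)|q-Q(\chi_n)|\le o(1)$. Hence $Q(\chi_n)\to q$ and $E(\chi_n)\to E_{min}(|q|)$.

We apply Theorem \ref{TCM} (ii) in the direction of $q$ and use the Sobolev inequality. Along a subsequence, there are points $x_n$ such that $\chi_n(x_n+\cdot)$ converges in $H^1_{loc}$ to a minimizer $\psi$, which solves (\ref{TW3}). This function is real analytic and not constant, so it cannot be equal to $1$ on a half-space. Hence ${\rm dist}(x_n,\R^3\setminus\mathcal C_n)\to\infty$. On any fixed ball we then have $\psi_n(x_n+\cdot)=(e^{h_n}\chi_n)(x_n+\cdot)$ for large $n$. Since $h_n\to0$ in $C^1$, we conclude that $\psi_n(x_n+\cdot)\to\psi$ in $H^1_{loc}(\R^3)$. \fin

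\end{document}
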